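\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\BN}[3]{\mathcal{M}^{#2}_{#1,#3}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Irreducibility of maximal Brill--Noether loci via degenerations}
\author{Claude}
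\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using limit linear series and Harer stability, we degenerate an arbitrary component of a Brill--Noether locus by splitting off one elliptic curve at a time. We deduce that $\BN{g}{r}{d}$, with $d\le g-1$ and $\rho<0$, is irreducible of codimension $-\rho$ if $g\ge 250000$ and $-\rho\le\sqrt{9g/8}-21$, and in every genus if $g-d+r\ge 60(2-\rho)$. In particular, in large genus all expected maximal Brill--Noether loci are irreducible, and they are exactly the irreducible components of the locus of Brill--Noether special curves.
\end{abstract}

\maketitle

\section*{Introduction}

By the Brill--Noether theorem, a general complex curve of genus $g$ carries a linear series of degree $d$ and dimension $r$, or $g^r_d$, exactly when
\[
\rho(g,r,d)\coloneqq g-(r+1)(g-d+r)\ge 0.
\]
When $\rho<0$, the curves with a $g^r_d$ form a proper closed subset $\BN{g}{r}{d}\subset\M_g$, called a \emph{Brill--Noether locus}. The union of these loci is the locus of \emph{Brill--Noether special} curves. It is already covered by the \emph{expected maximal} loci, of which there are about $\sqrt g$, with expected codimensions $-\rho$ as large as about $\sqrt g$.

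Auel and Haburcak \cite{AH} conjectured that, outside genus $7$, $8$ and $9$, no expected maximal locus contains another. Bud and Haburcak \cite[Theorem 1]{BH} proved that two expected maximal loci satisfy $\BN{g}{r}{d}\nsubseteq\BN{g}{s}{e}$ if $\rho(g,s,e)<\rho(g,r,d)$. Auel, Haburcak and Knutsen \cite{AHK} then proved the whole conjecture using K3 surfaces.

Both proofs exhibit one well-behaved component of $\BN{g}{r}{d}$. They leave open whether there are others, perhaps of excess dimension or contained in a different locus. In the literature, irreducibility is known for $r=1$, for $r=2$ in a range of degrees \cite{HT}, and for $\rho=-1$ \cite{EH89,Ste}. Equidimensionality is known for $\rho=-2$, and for $\rho=-3$ when $g\ge12$ \cite{Edi,EH89,Ste}. For $\rho\ge -g+3$ some component has the expected dimension \cite{Pfl}, see also \cite{BH,Tei}, and reducible loci do occur \cite{HT}. We refer to \cite[\S\S2--3]{Vog} for a recent survey. We show that in large genus the expected maximal loci have no other components.

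\begin{theoremintro}\label{thm:max}
Let $g\ge 250000$. Every expected maximal Brill--Noether locus $\BN{g}{r}{d}$ is irreducible of codimension $-\rho(g,r,d)$. These loci are exactly the irreducible components of the locus of Brill--Noether special curves.
\end{theoremintro}

The second sentence follows from the first and \cite{AHK}. The first is a special case of a result in which maximality plays no role.

\begin{theoremintro}\label{thm:irr}
Let $r\ge1$ and $d\le g-1$, and suppose that $\delta\coloneqq-\rho(g,r,d)>0$. Assume either
\begin{itemize}
\item[(A)] $g\ge 250000$ and $\delta\le\sqrt{9g/8}-21$, or
\item[(B)] $g-d+r\ge 60(\delta+2)$.
\end{itemize}
Then $\BN{g}{r}{d}$ is irreducible of codimension $\delta$.
\end{theoremintro}

Condition (B) holds if $g\ge60(r+1)(\delta+2)$, so for fixed $r$ the range of $\delta$ is linear in $g$. Along the way, we remove both maximality hypotheses from the theorem of Bud and Haburcak in the range (A).

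\begin{theoremintro}\label{thm:noncont}
Let $g\ge250000$, and let $Z\subset\M_g$ be an irreducible subvariety of codimension $\delta\le\sqrt{9g/8}-21$. If $\rho(g,s,e)<-\delta$, then $Z\nsubseteq\BN{g}{s}{e}$.
\end{theoremintro}

As in \cite{BH}, we distribute the codimension along a chain of curves. The difference is that we must find such a chain in the closure of a \emph{given} component. Following the strategy of Eisenbud--Harris \cite{EH89} and Edidin \cite{Edi}, we use the cohomology of $\M_g$ to force a degeneration, in our case one that splits off a general elliptic curve. We record ramification by a partition, as in \cite{EH87,Pfl}. A general elliptic curve absorbs at most one box of the partition. The key step is a Wronskian argument, which shows that if it absorbs a box and the boundary divisor is a product, then there is a second boundary divisor on which one condition has moved to the elliptic curve. Iterating, a component of excess dimension would produce a family of curves of genus about $3\delta$ with too large a partition. Once this is excluded, the same moves connect every component to a standard one.

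The numerical bounds come from the method. In particular, Theorem~\ref{thm:max} leaves finitely many genera open; see Remark~\ref{rem:open}.

\subsection*{Outline}
Section~\ref{sec:bg} fixes notation and states the results that we quote. In Section~\ref{sec:deg} we degenerate subvarieties of small codimension, and in Section~\ref{sec:base} we bound the partition at the end of the degeneration. Section~\ref{sec:split} contains the Wronskian argument. We prove Theorem~\ref{thm:noncont} in Section~\ref{sec:dim}, and Theorems~\ref{thm:max} and~\ref{thm:irr} in Section~\ref{sec:irr}.

\section{Background}\label{sec:bg}

We work over $\mathbb C$, on moduli stacks, and with rational cohomology. Subvarieties are closed and irreducible, and ``general'' means very general.

\subsection{Brill--Noether loci}\label{subsec:BN}
A locus $\BN{g}{r}{d}$ with $2\le d\le g-1$ and $\rho(g,r,d)<0$ is \emph{expected maximal} if $\rho(g,r,d+1)\ge0$ and $\rho(g,r-1,d-1)\ge0$. By \cite[Lemmas 1.1 and 4.1]{AHL}, such a locus satisfies
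\begin{equation}\label{eq:maxrho}
-\rho(g,r,d)\le r+1\le\sqrt g+1 .
\end{equation}
We use the following results.
\begin{itemize}
\item If $\rho<0$, every component of $\BN{g}{r}{d}$ has codimension at most $-\rho$ \cite[Theorem 0.1]{Ste}.
\item If $g\ge10$, no expected maximal locus is contained in another \cite[Theorem 1]{AHK}.
\item If $r+1\ge2$, $g-d+r\ge2$ and $0>\rho\ge-g+3$, the space of curves with a $g^r_d$ has a component of dimension $3g-3+\rho$ that is generically finite over $\M_g$ \cite[Theorem A]{Pfl}. Its general series is necessarily complete.
\item Let $(C,p,q)$ be a general twice-marked curve of genus $g$, and let $a_0<\dots<a_r$ and $b_0<\dots<b_r$ be vanishing sequences. Suppose that all $a_i+b_{r-i}-d+g$ are non-negative, and that $\rho'=g-\sum_i(a_i+b_{r-i}-d+g)\ge1$. Then the scheme of $g^r_d$'s with vanishing at least $a$ at $p$ and at least $b$ at $q$ is reduced and irreducible of dimension $\rho'$ \cite[Theorem 1.4]{COP}.
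\end{itemize}

\subsection{Pointed Brill--Noether loci}\label{subsec:pointed}
Fix a large integer $D$. Let $\cP_n\to\M_{n,1}$ be the space of triples $(C,p,L)$ with $\deg L=D$. It has dimension $4n-2$. Write the vanishing orders of $H^0(L)$ at $p$ in decreasing order as
\begin{equation}\label{eq:v}
v_i=D-n+1-i+\lambda_i .
\end{equation}
Then $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ is a partition, whose size and length we denote by $|\lambda|$ and $\ell(\lambda)$. Its diagram contains the box $(x,y)$, that is $\lambda_x\ge y$, if and only if some twist $L(jp)$ has $h^0\ge x$ and $h^1\ge y$. We write $x\times y$ for the rectangle with $x$ rows of length $y$. A \emph{corner} is an index $k$ with $\lambda_k>\lambda_{k+1}$. For a set $J$ of corners, $\lambda-J$ is obtained by removing the last box of each row in $J$, and $\lambda-k$ means $\lambda-\{k\}$.

For a subvariety $X\subset\cP_n$, let $\lambda(X)$ be the partition at its general point, and put
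\[
w(X)\coloneqq\dim X-\dim\M_{n,1}=n-\codim X .
\]
Some twist of $L$ is effective of degree $n-\lambda_1$, and some twist of $K\otimes L^{-1}$ is effective of degree $n-\ell(\lambda)$. Hence
\begin{equation}\label{eq:hook}
\lambda_1(X)+w(X)\le n\qquad\text{and}\qquad \ell(\lambda(X))+w(X)\le n .
\end{equation}

Given a partition $\lambda$, define $v_i$ by \eqref{eq:v}, and let $\W_n^\lambda\subset\cP_n$ be the degeneracy scheme where $h^0(L(-v_ip))\ge i$ for all $i$. Each of its components has codimension at most $|\lambda|$, that is, $w\ge n-|\lambda|$. For $s\ge\ell(\lambda)$, let $\G^\lambda_n$ be the space of $(C,p,L,V)$, where $V\subset H^0(L)$ has dimension $s$ and vanishing at least $v_1,\dots,v_s$ at $p$. The map $\G_n^\lambda\to\W_n^\lambda$ is surjective. It is an isomorphism near any point whose partition agrees with $\lambda$ in the first $s$ rows, since there $V=H^0(L(-v_sp))$.

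\subsection{Limit linear series}\label{subsec:lls}
We use \cite[\S\S2--3]{EH86}, with the moduli spaces of \cite{LO,Oss}. The space $\G_n^\lambda$ extends to a space $\overline\G{}_n^\lambda$ of limit linear series, proper over the pointed curves of compact type. All its components have dimension at least $4n-2-|\lambda|$. Over a boundary stratum, the refined series form an open subscheme. This subscheme is the disjoint union, over the vanishing sequences at the nodes, of the products of the spaces of aspects. The analogous statements hold with two marked points.

We mostly use the boundary divisor
\[
\Delta=\M_{n-1,1}\times\M_{1,2}
\]
of curves $C'\cup_qE$, where $E$ is elliptic and $p\in E$. The space $\cP_n$ extends properly over $\Delta$, with boundary $\cP_{n-1}\times\cE$, where $\cE$ is the threefold of all $(E,q,p,L)$ with $\deg L=D$. Closures of subvarieties of $\cP_n$ are taken in this extension.

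Fix $v_1>\dots>v_s$, and call $i$ a corner if $i=s$ or $v_{i+1}<v_i-1$. Consider a limit series on $C'\cup_qE$ with $s$ sections and vanishing at least $v$ at $p$. Let $v'_1>\dots>v'_s$ and $u_1<\dots<u_s$ be the vanishing orders at $q$ of its aspects on $C'$ and on $E$. Then
\begin{equation}\label{eq:compat}
v'_i+u_i\ge D\ge v_i+u_i .
\end{equation}
The second inequality holds because some section on $E$ vanishes along $v_ip+u_iq$. It is an equality only over the surface
\[
\Phi_i\coloneqq\{L\cong\cO_E(v_ip+(D-v_i)q)\}\subset\cE,
\]
and only if $i$ is a corner, as otherwise equality would also hold for $i+1$ and give $p\sim q$. In terms of \eqref{eq:v}, the $i$th row keeps its length on $C'$ if $v'_i=v_i+1$, and loses one box if $v'_i=v_i$.

For corners $k\ne l$, put $t=|v_k-v_l|\ge2$. The scheme $\Phi_k\cap\Phi_l$ is the smooth curve in $\Phi_k$ on which $t(p-q)\sim0$. Let $\Phi_{kl}$ be the component on which $p-q$ has order exactly $t$; it is an irreducible modular curve. The set of corners $j$ with $\Phi_{kl}\subset\Phi_j$ is
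\[
J(k,l)\coloneqq\{\text{corners } j : v_j\equiv v_k \bmod t\}.
\]
The next lemma is a form of the standard description of linear series on elliptic curves; compare \cite{COP,Pfl}.

\begin{lemma}\label{lem:elliptic}
Let $J$ be a set of corners. Put $u_i=D-v_i$ for $i\in J$, and $u_i=D-v_i-1$ otherwise. Let $\cB_J$ be the space of $(E,q,p,L,V)$ with vanishing exactly $u$ at $q$ and at least $v$ at $p$. Then $\cB_J\to\cE$ is injective and unramified, and factors through the scheme $\bigcap_{j\in J}\Phi_j$. If $|J|\le1$, the general point of this intersection comes from a series with vanishing exactly $v$ at $p$.
\end{lemma}

\begin{proof}
Divide $\{1,\dots,s\}$ into blocks by putting $i$ and $i+1$ together when neither lies in $J$ and $v_{i+1}=v_i-1$. If $j<s$ ends a block, then $v_j+u_{j+1}>D$, so $V(-v_jp)\cap V(-u_{j+1}q)=0$. These subspaces have dimensions at least $j$ and $s-j$, so they are complementary. Therefore $V$ is the direct sum, over the blocks $[i,j]$, of the spaces $V(-v_jp-u_iq)$, of dimension $j-i+1$. The bundle $L(-v_jp-u_iq)$ has degree $j-i+1$, or degree $0$ if $i=j\in J$. Thus
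\[
V=\bigoplus_{[i,j]}H^0(L(-v_jp-u_iq)).
\]
The evaluation maps defining the subspaces above have the largest ranks allowed on $\cB_J$. So the decomposition also holds for first order deformations, and for $j\in J$ it trivializes $L(-v_jp-u_jq)$. This proves the first assertion. If $|J|\le 1$ and $(E,q,p,L)$ is general in the intersection, none of the bundles of positive degree above is a multiple of $p$ or of $q$. The displayed sum then has vanishing exactly $u$ and $v$.
\end{proof}

\section{Degenerations of subvarieties of small codimension}\label{sec:deg}

In this section we show that one can repeatedly split off a general elliptic curve from any subvariety of small codimension. We begin with two auxiliary facts, whose proofs we include. The first combines a vanishing result of Faber with the positivity of the Hodge bundle, which is used in a related way in \cite{KS}.

\begin{lemma}\label{lem:class}
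A subvariety $Z\subset\M_g$ of codimension $\delta\le g-3$ has non-zero class in $H^{2\delta}(\M_g)$.
\end{lemma}

\begin{proof}
If the class is zero, then $[\overline Z]$ is a sum of classes pushed forward from the normalizations of the boundary divisors \cite[Corollaire 8.2.8]{Del}. The class $c_g(\EE)c_{g-1}(\EE)$ of the Hodge bundle vanishes on these \cite[Lemma 1]{Fab}. So it is enough to prove that
\[
\int_{\overline Z}c_g(\EE)\,c_{g-1}(\EE)\,c_1(\EE)^{g-2-\delta}>0 .
\]
By Mumford's relation $c(\EE)c(\EE^\vee)=1$, we may replace the Chern classes by the Segre classes $c(\EE^\vee)^{-1}$. Such a characteristic number is the integral of the corresponding forms of the Hodge metric over the smooth locus of $Z$ \cite[\S5]{Kol}.

At a point $[C]$, the curvature of $\EE$ in the direction $\omega\in H^0(K)$ is the semi-positive form $\xi_\omega(v)=\|v\cup\omega\|^2$, for $v\in H^1(T_C)$. The $k$th Segre form is a positive multiple of the average of $\xi_\omega^k$ over the unit sphere. Up to a positive factor, the integrand is therefore an average of the non-negative forms $\xi_\omega^g\wedge\xi_{\omega'}^{g-1}\wedge c_1^{g-2-\delta}$. It suffices to make one of these positive at one point.

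A general $C\in Z$ is not hyperelliptic, so $c_1$ is positive definite there. The form $\xi_\omega$ is the sum of the squared absolute values of a basis of $\omega H^0(K)\subset H^0(K^2)$. Hence it is enough that $U=\omega H^0(K)+\omega'H^0(K)$ has dimension $2g-1$ and meets the conormal space $N$ of $Z$ trivially. Let $B$ be a general effective divisor of degree $\delta=\dim N$. Then $N\cap H^0(K^2(-B))=0$ and $h^0(B)=1$, and $|K-B|$ is base point free by the general position theorem. Choose $\omega,\omega'\in H^0(K(-B))$ with no further common zero. Then $U\subset H^0(K^2(-B))$, and the base point free pencil trick gives $\dim U=2g-h^0(B)=2g-1$.
\end{proof}

\begin{lemma}[{cf.\ \cite{CGT}}]\label{lem:simple}
The general curve of a subvariety of $\M_n$ of codimension less than $n-1$ has simple Jacobian.
\end{lemma}

\begin{proof}
Otherwise the variation of Hodge structure splits on a generically finite cover. This gives $H^0(K)=U\oplus U'$ with $U,U'\ne0$ and with $U\cdot U'\subset H^0(K^2)$ conormal to the subvariety. But $\dim U\cdot U'\ge n-1$ by Hopf's lemma.
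\end{proof}

From now on we fix an integer $h\ge6$, the genus at which our degenerations stop.

\begin{defn}
Let $n\ge h$. A subvariety $Z\subset\M_{n,1}$ is \emph{admissible} if $\codim Z\le h/3$ and, in case $n>h$, some component $Y$ of $\overline Z\cap\Delta$ has the following properties: $Y$ dominates $\M_{1,2}$, and the closure of its image in $\M_{n-1,1}$ is admissible. A subvariety of $\cP_n$ is admissible if its image in $\M_{n,1}$ is.
\end{defn}

By induction on $n$, a subvariety that contains an admissible one is admissible. An admissible $X\subset\cP_n$ has $w(X)\ge-h/3$.

\begin{prop}\label{prop:adm}
If $g\ge h$ and $Z\subset\M_g$ is a subvariety of codimension $c\le h/3$, then its preimage in $\M_{g,1}$ is admissible.
\end{prop}

\begin{proof}
Let $\M^1_n$ be the space of pointed curves with a non-zero tangent vector at the marked point. It classifies the mapping class group of a surface with one boundary component. By Harer stability \cite{Har}, in the range due to Boldsen and Randal-Williams \cite[Theorems 1.1 and 1.2]{Wah}, the maps $H^i(\M_n)\to H^i(\M_n^1)$ and $H^i(\M_{n+1}^1)\to H^i(\M^1_n)$ are injective for $i\le 2n/3$.

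Call a subvariety of $\M_{n,1}$ of codimension $c$ \emph{detected} if its class pulls back non-trivially to $\M_n^1$. The preimage of $Z$ is detected, by Lemma~\ref{lem:class}. We show by induction on $n\ge h$ that a detected $Z_n\subset\M_{n,1}$ is admissible. This is clear for $n=h$.

For $n>h$, attaching a fixed general $(E,q,p)$ defines a map $j\colon\M^1_{n-1}\to\overline\M_{n,1}$. Opening the node by means of the tangent vector gives a homotopy from $j$ to the composition of the stabilization map with $\M_n^1\to\M_{n,1}$. Since $2c\le2(n-1)/3$, we get $j^*[\overline Z_n]\ne0$. The restriction of $[\overline Z_n]$ to the divisor $\Delta$ is a combination of the components of $\overline Z_n\cap\Delta$, so $j^*[Y]\neq0$ for one of them. Then $Y$ dominates $\M_{1,2}$, and some component of its general fiber is detected. That component is admissible by induction, and it lies in the image of $Y$ in $\M_{n-1,1}$.
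\end{proof}

\section{Special linear series in small codimension}\label{sec:base}

The following estimate serves as the base case for our dimension bounds. To reach all expected maximal loci, we need its leading coefficient to be smaller than $1/9$.

\begin{prop}\label{prop:base}
Every admissible $X\subset\cP_h$ satisfies $|\lambda(X)|\le\frac8{81}h^2+\frac{10}3h$.
\end{prop}

\begin{proof}
The image $Z\subset\M_h$ of $X$ has codimension at most $h/3$. Let $C\in Z$ be general, and let $L$ be a line bundle on $C$ with $h^0(L)=x$ and $h^1(L)=y$. We prove that
\begin{equation}\label{eq:xy}
x+y\le\tfrac23h+2\ \text{ if }x,y\ge2,\qquad\quad x+y\le\tfrac49h+3\ \text{ if }x,y\ge3 .
\end{equation}
This suffices. Indeed, the first two rows and the first two columns of $\lambda(X)$ then have at most $2(h+\frac23h)$ boxes, and there are at most $\frac12(\frac49h)^2$ other boxes.

We may assume that $(C,L)$ is general in a subvariety $W$ of the universal Picard variety that is generically finite over $Z$. Let $\mathcal K\subset H^0(L)\otimes H^0(K\otimes L^{-1})$ consist of the tensors $\sum s_i\otimes t_i$ with $\sum s_it_i=\sum s_i't_i=0$. It is the kernel of the Petri map with values in the cotangent space of the universal Picard variety. The image of that map is conormal to $W$, since all sections of $L$ deform along $W$ \cite[Chapter XXI, \S5]{ACG}. Hence $\codim\mathcal K\le\codim W\le 4h/3$.

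For $i\le\min(x,y)$, the tensors of rank at most $i$ form a cone of dimension $i(x+y-i)$. So \eqref{eq:xy} follows if $\mathcal K$ has no non-zero tensor of rank at most $2$, respectively $3$. The first statement holds because two independent sections have non-zero Wronskian. This proves the first inequality in \eqref{eq:xy}. In particular, every non-constant map $C\to\PP^1$ has degree at least $h/3+1$.

Suppose that $\mathcal K$ contains a tensor of rank $3$. The $s_i$ define a non-degenerate map $f\colon C\to\PP^2$, and the $t_i$ define its dual $f^\vee$, so $\deg f+\deg f^\vee\le2h-2$. We use the following principle of Arbarello and Cornalba \cite[Chapter XXI, \S9]{ACG}. At a general point of a family of distinct birational maps from curves to a surface, a non-zero tangent vector moves the image curve to first order.

\textbf{Case I:} $f$ is birational onto its image. Its normal sheaf modulo torsion is $f^*\cO(1)\otimes f^{\vee*}\cO(1)$, which has degree at most $2h-2$ and so at most $h$ sections. Then $\dim Z\le h$, which is false.

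\textbf{Case II:} $f$ is not birational. By Lemma~\ref{lem:simple}, its image is rational, and $f$ factors through a map $\phi\colon C\to\PP^1$ of degree $k\ge h/3+1$ onto the normalization. The degrees of the image and of its dual add up to at most $(2h-2)/k<6$, so both are conics. Thus $K-4A$ is effective, where $A=\phi^*(\infty)$.

Consider the triples $(C,\phi,\omega)$, where $\omega\ne0$ is a holomorphic differential vanishing on $4A$. Varying $C$ in $Z$, the coordinate on $\PP^1$ and the scale of $\omega$, we obtain a family $F$ with
\[
\dim F\ge\dim Z+4\ge\tfrac83h+1 .
\]
At its general point, $A$ is reduced. Moreover $(\phi,\omega/d\phi)$ maps $C$ birationally to its image in $\PP^1\times\PP^1$. Indeed, $\omega$ descends to the normalization of the image, which therefore has positive genus, and Lemma~\ref{lem:simple} applies.

Let $v$ be a tangent vector to $F$ along which the class of $\omega$ in $H^1(C,A;\mathbb C)$ is stationary. These are $2h+k-1$ linear conditions. Lift $v$ to the vector field $\tilde v$ along $C$ that annihilates $\phi$. Its poles are bounded by the ramification divisor $R\sim K+2A$. Integrating from a point of $A$, the function $G=\tilde v(\int\omega)$ is single valued and vanishes on $A$. It vanishes there to order $5$, because $\omega$ vanishes on $4A$ throughout the family. Hence $G\in H^0(R-5A)\cong H^0(K-3A)$. If $G=0$, then $\tilde v$ annihilates both $\phi$ and $\omega/d\phi$, so $v=0$ by the principle above.

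Both $3A$ and $K-3A$ have at least two sections. Riemann--Roch and the first inequality in \eqref{eq:xy} give $2h^0(K-3A)\le\frac53h+1-3k$. Therefore
\[
\dim F\le 2h+k-1+h^0(K-3A)\le\tfrac{17}6h-\tfrac12k-\tfrac12\le\tfrac83h-1,
\]
a contradiction.
\end{proof}

\section{Splitting off an elliptic curve}\label{sec:split}

To treat (A) and (B) together, we fix an integer $\sigma\ge0$ and ignore the first $\sigma$ columns of each partition. For $X\subset\cP_n$, let $\mu(X)$ be the partition with parts $\max(\lambda_i(X)-\sigma,0)$, and let $m(X)=|\mu(X)|$. We will take $\sigma=0$ for (A) and $\sigma=h$ for (B).

Suppose that $\mu(X)$ has length $s\ge1$, and define $v_1,\dots,v_s$ from $\lambda(X)$ by \eqref{eq:v}. The general point of $X$ carries the series $H^0(L(-v_sp))$, which has $s$ sections. Near $\Delta$ the universal bundle has two twists, with degree $D$ on $C'$ and on $E$ respectively. Let $\widetilde X$ be the closure of our family of series in the space of pairs of $s$-dimensional spaces of sections of these two twists. Then $\widetilde X\to\overline X$ is proper and birational. Its boundary has pure codimension one and consists of limit series satisfying \eqref{eq:compat}.

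\begin{defn}
Let $k$ be a corner of $\mu(X)$. A subvariety $X'\subset\cP_{n-1}$ is a \emph{splitting of $X$ at $k$} if
\[
w(X')=w(X),\qquad \mu(X')=\mu(X)-k,\qquad X'\times\Phi_k\subset\overline X .
\]
\end{defn}

In this case $X'\times\Phi_k$ has dimension $\dim X-1$, so it is a boundary component of $\overline X$.

\begin{lemma}\label{lem:step}
Let $X\subset\cP_n$ be admissible, with $n>h$ and $\mu(X)\neq\emptyset$. There is an admissible $X'\subset\cP_{n-1}$ such that $0\le w(X')-w(X)\le2$ and at most one box of $\mu(X)$ is missing from $\mu(X')$. If $w(X')=w(X)$ and $m(X')<m(X)$, then $X'$ is a splitting of $X$.
\end{lemma}

\begin{proof}
Let $Z\subset\M_{n,1}$ be the image of $X$, and let $Y\subset\overline Z\cap\Delta$ be as in the definition of admissibility. Let $j$ be the dimension of the general fiber of $X\to Z$. As $\lambda(X)\ne\emptyset$, we have $j<n$. Choose a disc in $\overline Z$ that is centered at a general point $C'\cup_qE$ of $Y$ and passes through general points of $Z$. Over it, the fibers $X_t$ specialize to an effective $j$-cycle in $J(C')\times E$.

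Some component of this cycle is not invariant under translation by $E$. Otherwise the non-zero Hodge class $[X_t]\in\bigwedge^{2j}H_1(C_t)$ would satisfy $\gamma\wedge[X_t]=0$ for all $\gamma\in H_1(E)$. The classes $\gamma$ with this property form a sub-Hodge structure, which would be all of $H_1(C_t)$ by Lemma~\ref{lem:simple}. This forces $j=n$.

Let $\Sigma$ be a boundary component of $\overline X$ containing the non-invariant component. It maps onto $Y$ with general fiber of dimension $j$. So the closure $X'$ of its image in $\cP_{n-1}$ is admissible, and $\Sigma\ne X'\times\cE$. It follows that $\dim X-3\le\dim X'\le\dim X-1$, which is the assertion on $w$.

At a general point of $\Sigma$ the class $p-q$ is not torsion, so this point lies over at most one of the surfaces $\Phi_i$. Lift it to $\widetilde X$. By \eqref{eq:compat}, we have $v'_i\ge v_i+1$ for all $i$, with at most one exception $k$. For an exceptional $k$ we have $v_k'\ge v_k$, the index $k$ is a corner, and $\Sigma\subset X'\times\Phi_k$. If $m(X')<m(X)$, there is such a $k$, and $\mu(X')=\mu(X)-k$. If also $w(X')=w(X)$, then $\Sigma=X'\times\Phi_k$ by dimension.
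\end{proof}

The next proposition moves a condition from $C'$ to $E$. It rests on the relation between refined series and ramification at the node, which goes back to \cite[\S2]{EH86}. No smoothness or dimension hypothesis on $X$ is needed.

\begin{prop}\label{prop:move}
Let $X'$ be a splitting of $X$ at $k$, and let $l\ne k$ be another corner of $\mu(X)$. There is a subvariety $X''\subset\cP_{n-1}$ containing $X'$ such that
\[
1\le w(X'')-w(X)\le2\qquad\text{and}\qquad\mu(X'')\supseteq\mu(X)-J(k,l).
\]
If $w(X'')=w(X)+1$, then $X''\times\Phi_{kl}\subset\overline X$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a boundary component of $\widetilde X$ mapping onto $X'\times\Phi_k$. Put $\bar v_k=v_k$ and $\bar v_i=v_i+1$ for $i\ne k$, and put $\bar u_i=D-\bar v_i$. Over a general point of $X'$ we have $v_i'\le\bar v_i$, because $\mu(X')=\mu(X)-k$. Over a general point of $\Phi_k$ we have $u_i\le\bar u_i$. By \eqref{eq:compat}, the general series on $\Sigma$ is refined, with orders $\bar v$ and $\bar u$. Set $N'=\sum\bar v_i$ and $N=\sum\bar u_i$, so that $N'+N=sD$.

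Choose $\xi\in\Sigma$ over a general point of $X'\times\Phi_{kl}$. By semicontinuity, $v'(\xi)=\bar v$ and $u(\xi)\ge\bar u$. At $\xi$, the aspect on $E$ has a section vanishing on $v_lp+\bar u_lq$. Since $\xi$ lies over $\Phi_l$, this section vanishes at $q$ to order $D-v_l$. As $l$ is a corner different from $k$, this number is none of the $\bar u_i$. Hence $\sum u_i(\xi)>N$.

We now find a second boundary component through $\xi$. Over a neighborhood of $\xi$, the universal curve has the equation $zz'=\tau$ near the node. Here $\tau$ cuts out the boundary, and $z'$ and $z$ restrict to coordinates on $C'$ and $E$. Choose local bases of the two spaces of sections, and let $R'$ and $R$ be their Wronskians with respect to $z'\partial_{z'}-z\partial_z$. Let $A'$ be the coefficient of $z'^{N'}$ in $R'$, and $A$ the coefficient of $z^N$ in $R$. Both are holomorphic functions on $\widetilde X$ near $\xi$. At a boundary point, $R'|_{C'}$ vanishes at $q$ to order exactly $\sum v'_i$, and $R|_E$ to order exactly $\sum u_i$. Therefore $A'(\xi)\ne0$ and $A(\xi)=0$.

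Where $\tau\neq0$, the two spaces of sections coincide, and the trivializations of the two twists differ by $z'^D$. Thus $R=\varphi\,z'^{-sD}R'$, where $\varphi$ is an invertible function on $\{\tau\ne0\}$. Comparing coefficients of $z'^{-N}$ gives
\[
\tau^NA=\varphi A' .
\]
So near $\xi$, the function $A$ vanishes only on the boundary. Its zero set contains $\xi$ and has codimension one. Hence $A$ vanishes on a branch of some boundary component $\Sigma^*$ through $\xi$.

Let $X''$ be the closure of the image of $\Sigma^*$ in $\cP_{n-1}$. Since $\xi$ lies over a general point of $X'\times\Phi_{kl}$, the image of $\Sigma^*$ contains $X'\times\Phi_{kl}$. In particular $X''\supset X'$. At a general point of $\Sigma^*$ we have $v'\le v'(\xi)=\bar v$, and so $u\ge\bar u$. Also $u\ne\bar u$, because $A=0$. Thus $J=\{i: v_i+u_i=D\}$ contains $k$ and at least one other corner. So $\Sigma^*$ lies over a curve in $\cE$, which must be $\Phi_{kl}$, and $J\subset J(k,l)$. Now \eqref{eq:compat} gives $\mu(X'')\supseteq\mu(X)-J$.

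Finally, the map $\Sigma^*\to X''\times\Phi_{kl}$ is generically injective. The aspect on $E$ is determined by its line bundle, by Lemma~\ref{lem:elliptic}. The aspect on $C'$ lies in $H^0(L'(-v_sq))$. Since $\lambda_{s+1}(X')\le\sigma<\lambda_s(X)$, this space has dimension at most $s$ at a general point of $X'$, and hence at a general point of $X''$. So that aspect is determined as well. It follows that $\dim X-2\le\dim X''\le\dim X-1$, and that the map is surjective if $\dim X''=\dim X-2$.
\end{proof}

Call a corner $k$ of a partition $\mu$ \emph{central} if $\mu_k-k$ is the average of the values of $\mu_i-i$ at the first and last corners. The only corner of a rectangle is central. We will use two observations.
\begin{itemize}
\item[(C1)] If $k$ is not central, then $J(k,l)=\{k,l\}$ for the corner $l$ maximizing $|v_k-v_l|$. If $k$ is central and $\mu$ is not a rectangle, then $|J(k,l)|=3$ for the first corner $l$.
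\item[(C2)] If $k$ is central and $\mu$ is neither a single row nor a single column, then $\mu-k$ has no central corner.
\end{itemize}
For (C2), note that the average is unchanged, and that no corner of $\mu-k$ lies on the diagonal of the removed box.

\section{Dimension bounds and non-containments}\label{sec:dim}

We now show that admissible families have at most the expected dimension, that is, $|\lambda(X)|+w(X)\le n$, in the ranges that we need. This is immediate when $w$ is large.

\begin{lemma}\label{lem:large}
Let $X\subset\cP_n$ be admissible with $w(X)\ge h$. Then $|\lambda(X)|+w(X)\le n$. If equality holds, then $X$ dominates $\M_{n,1}$.
\end{lemma}

\begin{proof}
We use induction on $n$. The statement is clear if $\lambda(X)=\emptyset$. Otherwise $n>h$ by \eqref{eq:hook}, and Lemma~\ref{lem:step} with $\sigma=0$ gives an $X'$ with
\[
|\lambda(X)|+w(X)\le|\lambda(X')|+1+w(X')\le n.
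\]
If equality holds, then $X'$ is a splitting and dominates $\M_{n-1,1}$. The closure of the image of $X$ then contains the divisor $\Delta$, so $X$ is dominant.
\end{proof}

In general, we arrange that the partition loses few boxes unless $w$ grows.

\begin{lemma}\label{lem:descent}
Let $X_0\subset\cP_n$ be admissible, and let $T\ge1$. There is a finite sequence of admissible subvarieties $X_j\subset\cP_{n-j}$ with the following properties, where $\mu_j$, $m_j$, $w_j$ are the invariants of $X_j$, and $t_j=w_j-w_0$.
\begin{itemize}
\item[(a)] $\eta_j\coloneqq m_j-m_0+t_j+j\ge0$.
\item[(b)] $m_j\ge m_0-5t_j-j/T-2$.
\item[(c)] $0\le t_{j+1}-t_j\le2$ and $|\mu_0\setminus\mu_j|\le j+2t_j$.
\item[(d)] For the last $j$, either $n-j=h$, or $m_j<(T+1)^2$, or $\mu_j$ is a single row or column.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $X_j$ does not satisfy (d), and let $X'$ be given by Lemma~\ref{lem:step}. If $w(X')>w_j$ or $m(X')\ge m_j$, put $X_{j+1}=X'$. Otherwise $X'$ is a splitting at a corner $k$, and we distinguish two cases.
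\begin{itemize}
\item If $k$ is central, and either $\eta_j=0$ or $\mu_j$ is a rectangle, put $X_{j+1}=X'$. We call this step \emph{neutral}.
\item If not, let $X_{j+1}=X''$ be given by Proposition~\ref{prop:move}, with $l$ as in (C1). It is admissible because it contains $X'$. Here $w$ increases. At most two boxes are lost, or three if $k$ is central, in which case $\eta_j\ge1$.
\end{itemize}
Properties (a), (c) and (d) follow from the construction.

For (b), let $\dist(\mu)$ be the minimum of $|\mu\setminus R|$ over rectangles $R$ with $|R|=|\mu|$. If $\mu$ is $x\times y$ minus one box, with $x,y\ge2$, then
\begin{equation}\label{eq:dist}
\dist(\mu)\ge\sqrt{xy}-1 .
\end{equation}
To see this, let $R=x'\times y'$ have $xy-1$ boxes, and put $e=|\mu\setminus R|=|R\setminus\mu|$. Neither rectangle contains the other, so by symmetry we may assume $x'>x$ and $y'<y$. Then $e\ge x-1$ and $e\ge y'$, whence $xy=xy'+e+1\le(e+1)^2$.

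Define
\[
\theta_j=\begin{cases}
-1&\text{if $\eta_j=0$ and $\mu_j$ has a central corner,}\\
0&\text{if $\eta_j=0$ and $\mu_j$ has no central corner,}\\
\min(1,\dist(\mu_j)/T)&\text{if $\eta_j\ge1$.}
\end{cases}
\]
Since $|\theta_j|\le1$, it suffices to show that $m_j+5w_j+\theta_j+j/T$ never decreases.

If $w$ increases, then $m$ drops by at most $3$ and $\theta$ by at most $2$. In a neutral step, $m$ drops by $1$ and $\eta$ is unchanged. Then $\theta$ rises by $1$, by (C2) if $\eta_j=0$, and by \eqref{eq:dist} if $\eta_j\ge1$. In the remaining steps, $w_{j+1}=w_j$ and $m_{j+1}\ge m_j$, so $\eta_{j+1}\ge1$ and $\theta_{j+1}\ge0$. This settles the cases $m_{j+1}>m_j$ and $\eta_j=0$. Otherwise $\mu_{j+1}$ arises from $\mu_j$ by moving at most one box, and $\theta$ drops by at most $1/T$.
\end{proof}

\begin{prop}\label{prop:A}
Let $g$ and $\delta\ge1$ satisfy the inequalities in \textup{(A)}, and let $h\le3\delta+7$. Let $X\subset\cP_n$ be admissible, with $n\le g$ and $|\lambda(X)|+5w(X)\ge g-4h/3$. Then $|\lambda(X)|+w(X)\le n$.
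\end{prop}

\begin{proof}
Suppose not, and apply Lemma~\ref{lem:descent} to $X_0=X$ with $\sigma=0$ and $T=\sqrt g/2$. By (a), we have $m_j+w_j>n-j$ for all $j$. So $w_j\le h-1$ by Lemma~\ref{lem:large}, and $\mu_j$ is not a row or a column by \eqref{eq:hook}. Now (b) gives
\[
m_j\ge m_0+5w_0-5(h-1)-2\sqrt g-2>g-\tfrac{19}3h-2\sqrt g .
\]
Since $h\le3.2\sqrt g$ and $\sqrt g\ge500$, this exceeds $(T+1)^2$. Hence the sequence ends in genus $h$, and Proposition~\ref{prop:base} yields
\[
g-2\sqrt g<\tfrac8{81}h^2+\tfrac{29}3h\le\tfrac89(\delta+19)^2-1\le(\sqrt g-1)^2-1 .
\]
The two ends are equal, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:B}
Let $\sigma=h$, and let $a\ge2$ and $b\ge18h$. Let $X\subset\cP_n$ be admissible, with $n\le ab$ and $\lambda_a(X)\ge b-4h$. Then $m(X)+ah+w(X)\le n$.
\end{prop}

\begin{proof}
Suppose not, and apply Lemma~\ref{lem:descent} to $X_0=X$ with $T=4$. Consider any $j$ such that $w_i<h$ for all $i<j$. As $w_0\ge-h/3$, we have $t_j\le\frac43h+1\le\frac32h$.

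Let $N$ be the number of rows of $\mu_j$, among the first $a$, that have length at most $1$. In $\mu_0$ these rows have length at least $13h$, so (c) gives $j\ge N(13h-1)-3h$. If $N\ge1$, then by (b)
\[
\eta_j\ge\tfrac34j-4t_j-2\ge\tfrac34N(13h-1)-\tfrac{33}4h-2\ge Nh ,
\]
where we use $h\ge6$. By (a), the bound $\eta_j\ge Nh$ also holds if $N=0$. Therefore
\begin{equation}\label{eq:excess}
m_j+(a-N)h+w_j>n-j .
\end{equation}
The left side is at most $|\lambda(X_j)|+w_j$, so $w_j<h$ by Lemma~\ref{lem:large}. By induction, this applies to every $j$.

We check that (d) never holds. If $\mu_j$ is empty or a column, then $N=a$ and $m_j\le\ell(\lambda(X_j))$. If it is a non-empty row, then $a-N\le1$ and $m_j+h=\lambda_1(X_j)$. In both cases \eqref{eq:excess} contradicts \eqref{eq:hook}. In particular $n-j\ne h$, because $\mu$ is empty in genus $h$. Finally, (b) gives
\[
m_j\ge a(b-5h)-\tfrac{15}2h-\tfrac14ab-2\ge\tfrac{19}2h-2>25 .\qedhere
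\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noncont}]
The case $\delta=0$ is the Brill--Noether theorem. Let $\delta\ge1$ and $h=3\delta+3$. If $Z\subset\BN{g}{s}{e}$, then some subvariety $X\subset\cP_g$ maps onto the preimage of $Z$ in $\M_{g,1}$ and has $\lambda(X)\supseteq(s+1)\times(g-e+s)$. It is admissible by Proposition~\ref{prop:adm}. It satisfies $w(X)\ge-\delta$ and $|\lambda(X)|>g+\delta$, which contradicts Proposition~\ref{prop:A}.
\end{proof}

\section{Irreducibility of Brill--Noether loci}\label{sec:irr}

In this section we assume the hypotheses of Theorem~\ref{thm:irr}. Put $a=r+1$ and $b=g-d+r$, so that $2\le a\le b$ and $ab=g+\delta$. Define
\[
x=\min(a,5),\qquad y=\lceil4(\delta+1)/x\rceil,\qquad \nu=x\times y,\qquad h=xy-\delta-1 .
\]
Then $x,y\ge2$ and $3\delta+3\le h\le3\delta+7$. We take $\sigma=0$ in case (A) and $\sigma=h$ in case (B).

Call a pair $(n,\lambda)$ \emph{relevant} if $\lambda\subset a\times b$ and the number $w=n-|\lambda|$ satisfies
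\[
-\delta\le w\le h\qquad\text{and}\qquad0\le g-n\le2(w+\delta)+2 .
\]

\begin{lemma}\label{lem:relevant}
Let $(n,\lambda)$ be relevant. Then $\nu\subset\lambda$ and $n>h$, and every non-zero part of $\lambda$ exceeds $\sigma$. Moreover, let $X\subset\W_n^\lambda$ be admissible with $w(X)\ge w$. Then $X$ is a component of $\W_n^\lambda$ with $w(X)=w$, and the parts of $\lambda(X)$ that exceed $\sigma$ are exactly the non-zero parts of $\lambda$.
\end{lemma}

\begin{proof}
The number of boxes of $a\times b$ missing from $\lambda$ is $(g-n)+w+\delta\le3(h+\delta)+2<4h$. To prove that $\nu\subset\lambda$, it is therefore enough to check that $(a-x+1)(b-y+1)\ge4h$. In case (B) this holds because $b\ge18h$ and $y\le h$. In case (A) we have $y-1\le\frac67b$: for $a\ge5$ use $y-1<\frac45(\delta+1)$ and $b\ge\sqrt g$, and for $a\le4$ use $y\le h$ and $b\ge g/4$. As $a-x+1\ge a/5$, the product is at least $g/35\ge14\sqrt g\ge4h$. It follows that $n\ge|\nu|-\delta>h$.

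In case (A) we have $|\lambda(X)|+5w(X)\ge n+4w\ge g-4\delta-2\ge g-4h/3$, so Proposition~\ref{prop:A} applies. In case (B) we have $\lambda_a\ge b-4h>\sigma$, so Proposition~\ref{prop:B} applies. In both cases
\[
n=|\lambda|+w\le m(X)+a\sigma+w(X)\le n,
\]
which gives the assertions on $w(X)$ and $\lambda(X)$. They also apply to any component of $\W_n^\lambda$ containing $X$, so $X$ is a component.
\end{proof}

Next we construct one component that splits at every corner.

\begin{lemma}\label{lem:standard}
Let $\lambda\supseteq\nu$ and $w=n-|\lambda|\ge-\delta$. There is an admissible $S\subset\W_n^\lambda$ with $w(S)=w$ and with the following property. For every corner $k$ with $\lambda-k\supseteq\nu$, there is an admissible $S'\subset\W_{n-1}^{\lambda-k}$ such that $w(S')=w$ and $S'\times\Phi_k\subset\overline S$.
\end{lemma}

\begin{proof}
We use series with $s=\ell(\lambda)$ sections. Apply Pflueger's theorem from \S\ref{subsec:BN} in genus $h$, with $h^0=x$ and $h^1=y$, so that $\rho=-\delta-1$. Marking a general point gives a component $G_h$ of $\G_h^\nu$ whose general partition is exactly $\nu$. It is generically finite over its image in $\M_{h,1}$, which has codimension $\delta+1\le h/3$.

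On twice-marked curves $(C,q,p)$ of genus $n-h$, consider the series whose vanishing is at least that prescribed by $(n,\lambda)$ at $p$, and at least complementary to that of $(h,\nu)$ at $q$. Here $\rho'=w+\delta+1\ge1$. By the theorem of Chan--Osserman--Pflueger, exactly one component $B$ of the space of these series dominates $\M_{n-h,2}$.

Choose partitions $\nu=\lambda^h\subset\lambda^{h+1}\subset\dots\subset\lambda^n=\lambda$, each step adding at most one box. For each step, Lemma~\ref{lem:elliptic} gives a family $B_j$ of series on elliptic curves, with $J=\emptyset$ or with $J$ the row of the added box. The product $B_{h+1}\times\dots\times B_n$ is a family of refined series on general chains of elliptic curves, of the expected relative dimension $\rho'$. By the dimension bound in \S\ref{subsec:lls}, it smooths to a family that dominates $\M_{n-h,2}$. Hence it lies in the closure of $B$, \emph{for every choice of the $\lambda^j$}.

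In particular, $G_h\times B$ is generically refined, and it is a component of the expected dimension of the restriction of $\overline\G{}^\lambda_n$ to its boundary divisor. So it lies in the closure of a component $G_n$ of $\G_n^\lambda$ of dimension $4n-2-|\lambda|$. Fix one such $G_n$, and let $S$ be its image in $\cP_n$.

For every choice of the $\lambda^j$, the closure of $G_n$ contains $G_h\times B_{h+1}\times\dots\times B_n$. Let $\xi_n$ be a general point of this product, and let $\xi_j$ be its restriction to the initial subchain of genus $j$. Near $\xi_j$, the $j-h$ equations of the nodes cut $\overline\G{}_j^{\lambda^j}$ down to $G_h\times B_{h+1}\times\dots\times B_j$, which has dimension $4j-2-|\lambda^j|-(j-h)$. So every component through $\xi_j$ has dimension exactly $4j-2-|\lambda^j|$, and none lies in the boundary. Imposing the last node and comparing dimensions, we find by descending induction components $G_j$ of $\G_j^{\lambda^j}$ with
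\[
\xi_j\in\overline G_j\qquad\text{and}\qquad G_{j-1}\times B_j\subset\overline G_j .
\]
Each $B_j$ dominates $\M_{1,2}$, so by ascending induction the image of $G_j$ is admissible. The series $\xi_j$ is isolated among the series with the same line bundles, so $G_j$ is generically finite over $\cP_j$. Thus $S$ is admissible and $w(S)=w$. Given $k$, choose $\lambda^{n-1}=\lambda-k$, and let $S'$ be the image of $G_{n-1}$.
\end{proof}

Put $\iota(\lambda)=0$ if $\lambda$ has a central corner, and $\iota(\lambda)=1$ otherwise.

\begin{theorem}\label{thm:unique}
Let $(n,\lambda)$ be relevant, with $g-n\le2(w+\delta)+\iota(\lambda)$. Then $\W_n^\lambda$ has exactly one admissible component, and it is generically reduced.
\end{theorem}

\begin{proof}
We use induction on $n$. By Lemma~\ref{lem:relevant}, the subvariety $S$ of Lemma~\ref{lem:standard} is an admissible component. Let $X$ be any admissible component. By the same lemma, $\G_n^\lambda\to\W_n^\lambda$ is an isomorphism near the general points of $X$ and $S$.

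If $w=h$, then $X$ and $S$ dominate $\M_{n,1}$ by Lemma~\ref{lem:large}. The general fiber of $\G_n^\lambda\to\M_{n,1}$ is reduced and irreducible, by the theorem of Chan--Osserman--Pflueger with no condition at $q$. The assertion follows.

Suppose that $w<h$. Then $(n-1,\lambda-k)$ is relevant for every corner $k$. The subvariety $X'$ of Lemma~\ref{lem:step} lies in some $\W_{n-1}^{\lambda-k}$. By Lemma~\ref{lem:relevant} it has $w(X')=w$ and $m(X')=m(X)-1$, so it is a splitting of $X$ at $k$. For the same reason, the subvariety $S'$ of Lemma~\ref{lem:standard} is a splitting of $S$ at this $k$.

\textbf{Case I:} $k$ is central. Put $J=\{k\}$ and $\Phi=\Phi_k$. By (C2), the pair $(n-1,\lambda-J)$ satisfies the hypothesis of the theorem. So $X'=S'$ by induction.

\textbf{Case II:} $k$ is not central. Choose $l$ as in (C1), and put $J=\{k,l\}$ and $\Phi=\Phi_{kl}$. The pair $(n-1,\lambda-J)$ satisfies the hypothesis of the theorem, with $w+1$ in place of $w$. Proposition~\ref{prop:move} gives admissible subvarieties $X''$ and $S''$ of $\W_{n-1}^{\lambda-J}$. By Lemma~\ref{lem:relevant} they are components with $w(X'')=w(S'')=w+1$, and they coincide by induction.

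In both cases, $\overline X$ and $\overline S$ contain $Y\times\Phi$, where $Y$ is the unique admissible component of $\W_{n-1}^{\lambda-J}$. Consider a point $\xi$ of $\overline\G{}_n^\lambda$ over a general point of $Y\times\Phi$, with $s=\ell(\lambda)$. The partition of $Y$ bounds each $v_i'$ from above. The general point of $\Phi$ lies on $\Phi_j$ for no corner $j\notin J$, and this bounds each $u_i$ from above. The two bounds add up to $D$, so by \eqref{eq:compat} both are attained.

Thus $\xi$ is refined. Its aspect on $C'$ is the unique point of $\G_{n-1}^{\lambda-J}$ over the given point of $Y$, and this is a smooth point by induction. Its aspect on $E$ lies in $\cB_J$. By Lemma~\ref{lem:elliptic}, the point $\xi$ is unique, and the tangent space at $\xi$ to the restriction of $\overline\G{}_n^\lambda$ to $\Delta$ has dimension at most
\[
\dim Y+\dim\Phi=(4n-6-|\lambda|+|J|)+(3-|J|)=4n-3-|\lambda| .
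\]
This restriction is cut out by one equation, and $\overline\G{}_n^\lambda$ has dimension at least $4n-2-|\lambda|$. Hence $\overline\G{}_n^\lambda$ is smooth at $\xi$. By properness, the components corresponding to $X$ and to $S$ both pass through $\xi$. They therefore coincide and are generically reduced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
The image of $\W_g^{a\times b}$ in $\M_{g,1}$ is the preimage of $\BN{g}{r}{d}$. By Steffen's theorem and Proposition~\ref{prop:adm}, every component of this preimage is admissible, and so is the image of an admissible component of $\W_g^{a\times b}$. The pair $(g,a\times b)$ satisfies the hypothesis of Theorem~\ref{thm:unique} with $w=-\delta$, so there is exactly one such component $X$. Hence $\BN{g}{r}{d}$ is irreducible. Its codimension is at most $\delta$ by Steffen's theorem, and at least $\delta$ because $w(X)=-\delta$.
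\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
For $g\ge250000$ we have $\sqrt g+1\le\sqrt{9g/8}-21$. By \eqref{eq:maxrho}, every expected maximal locus satisfies (A), so it is irreducible of the expected codimension. These loci cover the Brill--Noether special curves, and by \cite{AHK} none of them contains another.
\end{proof}

\begin{remark}\label{rem:open}
For $g<250000$, condition (B) still covers the expected maximal loci with $g-d+r\ge60(r+3)$. We do not settle the irreducibility of the finitely many others. Nor do we obtain a range for $-\rho$ that is linear in $g$ uniformly in $r$. The square root in (A) comes from the quadratic term in Proposition~\ref{prop:base}.
\end{remark}

\end{document}
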